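# Compactness in arbitrary rank for flat complex connections and the Vafa–Witten, Kapustin–Witten and ADHM equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the groups SU(2) and SO(3), Taubes proved that diverging sequences of flat complex connections, and of solutions of the Kapustin–Witten and Vafa–Witten equations, converge after rescaling to $\mathbb Z/2$ harmonic forms. We extend this to every compact connected group and, for flat connections, to every dimension. No Kähler hypothesis is made. Modulo gauge, the rescaled Higgs fields converge uniformly to a Hölder continuous multivalued harmonic form, which is smooth off a set of codimension two. The fields split exponentially fast according to the centralizer of the limit. We also treat the $\mathrm{ADHM}_{1,k}$ Seiberg–Witten equations for all $k$. The main tool is a barrier function derived from Luchese's target-stress argument for $Q$-valued maps.

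## 1. Introduction

### 1.1 The problem

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$. Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$, Cartan subalgebra $\mathfrak t$ and Weyl group $W$, and let $P\to M$ be a principal $G$-bundle. We consider four equations for a smooth connection $A$ and a smooth section $a$ of $V\otimes\operatorname{ad}P$, where $V$ is a fixed Euclidean bundle.

* **(Flat)** Here $V=T^*M$, and $d_Aa=0$, $d_A^*a=0$, $F_A=\frac12[a\wedge a]$. Thus $A+ia$ is a flat $G^{\mathbb C}$-connection with a harmonic metric.
* **(KW)** Here $M^4$ is oriented, $V=T^*M$, and $(d_Aa)^-=0$, $d_A^*a=0$, $F_A^+=\frac12[a\wedge a]^+$. On a closed manifold, the other members of the Kapustin–Witten family reduce to (Flat), or to (KW) with the opposite orientation [KW].
* **(VW)** Here $M^4$ is oriented and $V=\Lambda^+\oplus\mathbb R$. The Vafa–Witten equations are the Seiberg–Witten equations $D_Aa=0$, $F_A^+=\mu(a)$ of the representation $\mathbb H\otimes\mathfrak g$. For $a\in\Omega^+(\operatorname{ad}P)$ they read $d_Aa=0$, $F_A^+=\frac12[a;a]$, in the notation of [T3].
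* **(ADHM)** Here $M^3$ is oriented, $G=\mathrm U(k)$, and $V$ is a Clifford bundle of rank four. There is also a spinor $\Psi$ in the representation $\mathbb H\otimes_{\mathbb C}\mathbb C^k$. The $\mathrm{ADHM}_{1,k}$ equations are $D_A\Psi=0$, $D_Aa=0$, $F_A=\mu(\Psi)+\mu(a)$; see [DW, WZ].

In each case the first-order equation for $a$ is the twisted version of a Dirac-type equation $D\lambda=0$ for sections of $V$.

For a sequence of solutions put $R_j=\|a_j\|_{L^2}$, or $R_j=\|(\Psi_j,a_j)\|_{L^2}$ for (ADHM). If $R_j$ is bounded, Uhlenbeck's theory applies. The compactness problem is to describe what happens when $R_j\to\infty$.

### 1.2 Previous results

For $G=\mathrm{SU}(2)$ or $\mathrm{SO}(3)$, Taubes solved this problem for (Flat) in dimension three [T1], for the Kapustin–Witten family [T2], and for (VW) [T3]. The limit is a $\mathbb Z/2$ harmonic form, whose zero set has codimension at least two [T4] and is rectifiable [Z].

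Haydys and Walpuski [HW] treated the abelian equations with several spinors. Walpuski and Zhang [WZ] proved an abstract theorem in dimension three and deduced compactness for $\mathrm{ADHM}_{1,2}$. This partially verified a conjecture of Doan and Walpuski [DW, Conjecture 5.26] about all $k$. Parker [P] improved the convergence in these settings to $C^\infty_{\rm loc}$.

In higher rank, the results I know require $M$ to be Kähler, so that the characteristic polynomial of the Higgs field is holomorphic. See Mochizuki [M] and Sagman–Smillie [SS] for Riemann surfaces, He [H] for the Hitchin–Simpson equations, and Chen [C] for (VW).

The new difficulty in higher rank is that a nonzero commuting tuple can have a nonabelian centralizer. One must control all the eigenvalues of $a$, and not only $|a|$. For example, the algebraic criterion $|\mu(a)|\le C|\mu(a)\cdot a|$ of [WZ] fails for $\mathrm{SU}(3)$ near a tuple with a double eigenvalue.

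### 1.3 New results

Commuting elements of $V\otimes\mathfrak g$, modulo $G$, form the space $(V\otimes\mathfrak t)/W$. Such an element is *regular* if its centralizer in $\mathfrak g$ is abelian.

**Theorem 1 (compactness).** *Consider a sequence of solutions of one of the four equations with $R_j\to\infty$. After passing to a subsequence, the following hold.*

1. *The $G$-orbits of $a_j/R_j$ converge uniformly on $M$ to a Hölder continuous section $\nu$ of $(V\otimes\mathfrak t)/W$ with $\|\nu\|_{L^2}=1$. For (ADHM), $\Psi_j/R_j\to0$ uniformly.*
2. *There is a closed set $Z\subset M$ of Hausdorff dimension at most $n-2$, off which $\nu$ is locally represented by a smooth section $\lambda$ of $V\otimes\mathfrak t$ with $D\lambda=0$. The conjugacy class of the centralizer of $\lambda$ is constant on $M\setminus Z$.*

**Theorem 2 (exponential decoupling).** *Consider (Flat), (KW) or (VW). Let $x_0\in M$, and let $\mathfrak h$ be the centralizer of a representative of $\nu(x_0)$. There is a ball $B$ about $x_0$ carrying, for large $j$, subbundles $\mathfrak h_j\subset\operatorname{ad}P|_B$ with fibres conjugate to $\mathfrak h$, whose orthogonal projections $\Pi_j$ satisfy*
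$$\sup_B|a_j-\Pi_ja_j|+\|\nabla_{A_j}\Pi_j\|_{L^2(B)}\le Ce^{-cR_j}.$$

**Theorem 3 (connections).** *Suppose that $\nu$ is regular at one point. Then it is regular on $M\setminus Z$, and the following hold on every open set $\Omega\Subset M\setminus Z$. Convergence is understood along a subsequence and after gauge transformations.*

1. *For (KW) and (VW), $|F^+_{A_j}|\le Ce^{-cR_j}$.*
2. *For (Flat), $|F_{A_j}|\le Ce^{-cR_j}$. The pairs $(A_j,a_j/R_j)$ converge smoothly to a pair $(A,\varphi)$ with $F_A=0$, $[\varphi\wedge\varphi]=0$ and $d_A\varphi=d_A^*\varphi=0$.*
3. *For (ADHM) and every $p<\infty$, $A_j\rightharpoonup A$ in $W^{1,p}$ and $(\Psi_j,a_j/R_j)\rightharpoonup(\Psi,\varphi)$ in $W^{2,p}$. The centralizer of $\varphi$ is an $A$-parallel Cartan subbundle. If $\Pi$ is the projection onto it, then $D_A\varphi=0$, $D_A\Psi=0$ and $F_A=\Pi\mu(\Psi)$.*

Theorems 1 and 2 assume nothing about $\nu$. The hypothesis of Theorem 3 is automatic for $\mathfrak g=\mathfrak{su}(2)$, but it cannot be dropped in general. To see this, take a diverging ray of $\mathrm{SU}(2)$ Hitchin solutions on a surface, and add a central harmonic form that diverges faster. The resulting $\mathrm U(2)$ curvature blows up at the simple zeros of the quadratic differential, which $\nu$ does not detect.

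I do not prove convergence of the connections off a larger set when $\nu$ is nowhere regular. Nor do I prove that $Z$ is rectifiable.

### 1.4 Method

Luchese [L] proves a homogeneity gap for $Q$-valued maps by pushing the tensor $\sum_i\partial_iu\otimes\partial_iu$ forward to the target. In a limit, this stress balances loads at finitely many points. A first-order elliptic constraint gives an *aperture bound*, which prevents the stress from being purely radial. Such a stress cannot carry a point load.

We replace the finite set by a $G$-orbit of commuting tuples, and we derive an aperture bound (3.4) from the Dirac equation. We then put the absence of loads in dual form. Each such orbit is the zero set of a nonnegative function that is subharmonic along every solution, up to errors independent of $R_j$ (Proposition 3.1). Uniform convergence follows from the mean value inequality, without any curvature estimate.

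## 2. A common form of the equations

Throughout, $\Delta=-d^*d$, and $c,C$ denote positive constants independent of $j$.

Let $S,S'$ be Euclidean $G$-modules with equivariant maps $\gamma_1,\dots,\gamma_n:S\to S'$ satisfying $\gamma_i^*\gamma_l+\gamma_l^*\gamma_i=2\delta_{il}$. The operators $\sigma_{il}=\gamma_i^*\gamma_l-\delta_{il}$ are skew and commute with $G$. For $F\in\Lambda^2\mathbb R^n\otimes\mathfrak g$ set
$$F\cdot\Phi=-\sum_{i<l}\sigma_{il}F_{il}\Phi,\qquad\langle\mu(\Phi,\Phi'),F\rangle=\langle F\cdot\Phi,\Phi'\rangle,\qquad\mu(\Phi)=\mu(\Phi,\Phi).$$
The map $\mu(\cdot,\cdot)$ is symmetric and bilinear. Up to a positive constant, $\mu$ is the quadratic term in the curvature equations of §1.1.

In our examples $S=V\otimes\mathfrak g$, with the extra summand $\mathbb H\otimes_{\mathbb C}\mathbb C^k$ for (ADHM). In a local trivialization the covariant derivative is $\nabla=d+A+A^0$. The background term $A^0$ is fixed, commutes with $G$, and acts on $V\otimes\mathfrak g$ through $\mathfrak{so}(V)$.

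The operator $D_A=\sum\gamma_i\nabla_i$ satisfies
$$D_A^*D_A\Phi=\nabla^*\nabla\Phi+F_A\cdot\Phi+\mathcal R\Phi,$$
where $\mathcal R$ is a fixed endomorphism, acting on $V\otimes\mathfrak g$ through $V$. For (KW) and (VW), only $F_A^+$ contributes to $F_A\cdot\Phi$.

Put $\varphi=a/R$. Let $\Phi=\varphi$, or $\Phi=(\Psi/R,\varphi)$ for (ADHM). Each of the four equations implies
$$\sum_i\gamma_i\nabla_i\Phi=0,\qquad-\nabla^*\nabla\Phi=\kappa\,\mu(\Phi)\cdot\Phi+\mathcal R\Phi,\qquad\|\Phi\|_{L^2}=1,\tag{2.1}$$
where $\kappa$ is a fixed positive multiple of $R^2$.

On $V\otimes\mathfrak g$, the components of $\mu(a)$ are linear combinations of brackets, and
$$|\mu(a)|^2=\text{const}\cdot\sum_{\alpha,\beta}|[a_\alpha,a_\beta]|^2.\tag{2.2}$$
Indeed, for (Flat), $\mu(a)_{il}=2[a_i,a_l]$. In the other cases the components are, in a suitable basis, a constant times $[a_0,a_1]+[a_2,a_3]$ and its cyclic permutations. The cross terms then cancel by the Jacobi identity.

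For a subalgebra $\mathfrak h$, put $\mathfrak m=\mathfrak h^\perp$ and denote components by subscripts. Then
$$\mu(V\otimes\mathfrak h,V\otimes\mathfrak h)\subset\Lambda^2\otimes\mathfrak h,\qquad\mu(V\otimes\mathfrak h,V\otimes\mathfrak m)\subset\Lambda^2\otimes\mathfrak m.\tag{2.3}$$
Write $N_T=(\mathfrak gT)^\perp$ for the normal space of the orbit through $T$.

**Lemma 2.1.** *Let $T\in V\otimes\mathfrak g$ be commuting, with centralizer $\mathfrak h$. Then $V\otimes\mathfrak h\subset N_T$, and $\mu(T,\cdot)$ is injective on $N_T\cap(V\otimes\mathfrak m)$. For small $\psi\in N_T$ we have $|\psi_{\mathfrak m}|\le C|\mu(T+\psi)|$.*

*Proof.* The space $N_T$ is defined by $\sum_\alpha[T_\alpha,\psi_\alpha]=0$, so it contains $V\otimes\mathfrak h$. Suppose that $\psi\in N_T$ and $\mu(T,\psi)=0$. Applying (2.2) to $T+t\psi$ gives $[T_\alpha,\psi_\beta]=[T_\beta,\psi_\alpha]$. Hence
$$\sum_\alpha[T_\alpha,[T_\alpha,\psi_\beta]]=\Big[T_\beta,\sum_\alpha[T_\alpha,\psi_\alpha]\Big]=0,$$
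so $\psi_\beta\in\mathfrak h$. This proves injectivity. By (2.3), the $\mathfrak m$-component of $\mu(T+\psi)$ is $2\mu(T,\psi_{\mathfrak m})+O(|\psi||\psi_{\mathfrak m}|)$, which gives the estimate. ∎

**Lemma 2.2.** *For (ADHM), $|\Psi|^2+|\mu(a)|\le C|\mu(\Psi)+\mu(a)|$ for all $(\Psi,a)\in S$.*

*Proof.* We use the known fact that $\mu(\Psi)+\mu(a)=0$ forces $\Psi=0$ ([N, Proposition 2.9]; [DW, Appendix D]). It suffices to bound $|\Psi|^2$, and we argue by induction on $k$.

If the bound fails, there are $\Psi_j$ of norm one and traceless $a_j$ with $\mu(\Psi_j)+\mu(a_j)\to0$. The quoted fact shows that $t_j=|a_j|\to\infty$; in particular $k\ge2$. A subsequence of $a_j/t_j$ converges to a nonzero traceless commuting tuple $T$. Its centralizer is $\mathfrak h=\bigoplus_b\mathfrak u(k_b)$, with all $k_b<k$.

After conjugation, $a_j/t_j\in T+N_T$. Lemma 2.1 gives $|(a_j)_{\mathfrak m}|\le C|\mu(a_j)|/t_j\to0$. Taking $\mathfrak h$-components, we obtain $\mu(\Psi_{j,b})+\mu(a_{j,b})\to0$ in each block. By induction $\Psi_j\to0$, a contradiction. ∎

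Thus, in all four cases, $\mu^{-1}(0)$ is the set of commuting elements of $V\otimes\mathfrak g$. Since $\mu(T,\cdot)$ vanishes on $V\otimes\mathfrak h$ and on the spinor summand, the two lemmas also show that every $T\in\mu^{-1}(0)$ satisfies
$$|\mu(T,\psi)|\le C|\mu(T+\psi)|\quad\text{for all small }\psi\in N_T.\tag{2.4}$$

## 3. The barrier

This section is finite-dimensional. Call $(\Phi,p,\kappa)\in S\times S^n\times[0,\infty)$ *admissible* if $\sum\gamma_ip_i=0$. For a function $u$ on $S$ put
$$\mathcal Lu=\sum_iD^2u(\Phi)(p_i,p_i)+\kappa\langle\operatorname{grad}u(\Phi),\mu(\Phi)\cdot\Phi\rangle,\qquad\delta u=\big(du_\Phi(p_i)\big)_i\in\mathbb R^n.$$
The operators $\mathcal L$ and $\delta$ obey the same chain rule as the Laplacian and the gradient. For $f=\frac12|\Phi|^2$ we have
$$\mathcal Lf=E:=|p|^2+\kappa|\mu(\Phi)|^2.$$

**Proposition 3.1.** *Let $T\in\mu^{-1}(0)$ satisfy (2.4), and let $O=G\cdot T$. There is a $G$-invariant function $U\in C^2(S)$ such that $U\ge0$, $U^{-1}(0)=O$, and $\mathcal LU\ge0$ for every admissible triple.*

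*Proof.* Constants may depend on $T$, but not on $p$ or $\kappa$.

**Step 1: a weighted distance.** Near $O$, write $\Phi=\tau+\psi$, where $\tau\in O$ is the nearest point and $\psi\in N_\tau$. Since $\mu$ vanishes on $O$, the kernel of $\mu(\tau,\cdot)$ contains $\mathfrak g\tau$. Let $\chi\in N_\tau$ be the projection of $\psi$ onto the orthogonal complement of this kernel. By (2.4),
$$|\chi|\le C|\mu(\tau,\psi)|\le C|\mu(\Phi)|.$$
Define a Euclidean norm on $N_\tau$ by $\|\psi\|^2=|\psi|^2+|\chi|^2$. Set $d=\|\psi\|$ and $q=d^2/2$. The function $q$ is smooth and invariant near $O$.

Its gradient is $\psi+\chi+w$ for some $w\in\mathfrak g\tau$. Write $w=\xi\tau$ with $|\xi|\le C|w|$. Invariance gives
$$0=\langle\operatorname{grad}q,\xi\Phi\rangle=|w|^2+\langle\chi+w,\xi\psi\rangle,$$
so $|w|\le Cd|\chi|$ for small $d$. Since $\mu(\tau,\chi)=\mu(\tau,\psi)$ and $\mu(\tau,w)=0$,
$$\mu(\Phi,\operatorname{grad}q)=\mu(\Phi)+\mu(\psi,\chi+w)=\mu(\Phi)+O(d|\mu(\Phi)|).$$

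Let $X_i$ be the $N_\tau$-component of $p_i$. Then $D^2q(\tau)(p_i,p_i)=\|X_i\|^2$, and therefore
$$\mathcal Lq=\|X\|^2+\kappa|\mu(\Phi)|^2+O(dE).\tag{3.1}$$
For $d>0$, decompose $X_i=\zeta_i\psi/d+X_i'$ orthogonally with respect to $\|\cdot\|$. Then
$$\delta d=\zeta+O(d|p|),\qquad\|X'\|^2=\|X\|^2-|\zeta|^2.\tag{3.2}$$

**Step 2: the aperture bound.** Write $p_i=X_i+\xi_i\tau$. The condition $\mu(\tau)=0$ says that $\langle\sigma_{il}\xi\tau,\tau\rangle=0$ for all $\xi\in\mathfrak g$. Consequently
$$\Big|\sum_i\gamma_i\xi_i\tau\Big|^2=\sum_i|\xi_i\tau|^2-\sum_{i<l}\langle\sigma_{il}[\xi_i,\xi_l]\tau,\tau\rangle=\sum_i|\xi_i\tau|^2.$$
Since $\sum\gamma_i\xi_i\tau=-\sum\gamma_iX_i$, this yields
$$|p|\le C\|X\|.\tag{3.3}$$

The same condition gives $\langle\gamma_i\xi\tau,\gamma_l\tau\rangle=0$ for all $i,l,\xi$. Pair the equation $\sum\gamma_ip_i=0$ with $\sum\zeta_l\gamma_l\tau$. The Clifford relation gives
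$$|\zeta|^2\,|\langle\psi/d,\tau\rangle|\le C|\zeta|\,\|X'\|.$$
Because $\tau\in N_\tau$, we also have $\delta_if=\langle X_i,\tau\rangle+O(d|p|)$. Hence
$$|\delta f|^2\le C\|X'\|^2+Cd^2|p|^2.\tag{3.4}$$
In words, a stress that is purely radial about $O$ carries no flux of $f$, to leading order.

We now use the identity $d\,\mathcal Ld=\mathcal Lq-|\delta d|^2$. For small $d>0$, (3.1)–(3.4) give the two inequalities
$$d\,\mathcal Ld\ge c_0E-|\delta d|^2,\qquad d\,\mathcal Ld\ge c_0|\delta f|^2-C_0\,dE.$$
Put $\Lambda=C_0/c_0$, and combine them with weights $\Lambda d$ and $1-\Lambda d\ge\frac12$. The result is
$$d\,\mathcal Ld\ge\tfrac12c_0|\delta f|^2-\Lambda d\,|\delta d|^2.$$
Set $r=(e^{\Lambda d}-1)/\Lambda\ge d$ and $b=c_0/2$. For some $\rho>0$ we then have
$$r\,\mathcal Lr\ge b|\delta f|^2,\qquad|\delta r|^2\le C_1E\qquad\text{on }\{0<r\le\rho\}.\tag{3.5}$$

**Step 3: the global function.** We seek $U=h(r)e^{Kf}$ with $\omega=h'/h\ge0$. By (3.5),
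$$\frac{\mathcal LU}U\ge\Big(\frac{b\omega}r+K^2\Big)|\delta f|^2+2K\omega\,\delta r\cdot\delta f+\Big(\omega'+\omega^2+\frac K{C_1}\Big)|\delta r|^2.$$
Minimizing over $\delta f$ shows that $\mathcal LU\ge0$ provided that
$$\omega'+\frac{b\omega^3}{b\omega+K^2r}+\frac K{C_1}\ge0.\tag{3.6}$$

Let $\ell(s)=\sqrt{\log(1+s^2)}$. Then $0\le\ell'\le1$ and $s\ell\ell'\le1$. Fix an integer $m\ge3$ with $bm+1\le bm^2$. Fix a smooth cutoff $0\le\theta\le1$ that equals $1$ on $[0,\rho/2]$ and vanishes near $\rho$. Define
$$\omega(r)=\frac{mK\,\theta(r)}{\ell(Kr)}.$$

On $(0,\rho/2]$, with $s=Kr$, the first two terms of (3.6) add up to
$$\frac{mK^2}{\ell^2}\Big(\frac{bm^2}{bm+s\ell}-\ell'\Big).$$
This is nonnegative, because $\ell'(bm+s\ell)\le bm+1$. On $[\rho/2,\rho]$,
$$|\omega'|\le mK\Big(\frac{\sup|\theta'|}{\ell(K\rho/2)}+\frac2{\rho\,\ell(K\rho/2)^3}\Big).$$
Since $\ell(s)\to\infty$, this is at most $K/C_1$ for large $K$. So (3.6) holds.

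Put $h(r)=\exp(-\int_r^\rho\omega)$, and extend $U$ by $e^{Kf}$ outside $\{r<\rho\}$. There $\mathcal LU\ge0$ because $\mathcal Lf\ge0$. Near $r=0$ the function $\omega-m/r$ is smooth, so $h$ is $r^m$ times a smooth positive function. Thus $U$ is $C^2$, and its 2-jet vanishes on $O$. ∎

## 4. Uniform convergence

Let $(A_j,\Phi_j,\kappa_j)$ solve (2.1) with $\kappa_j\to\infty$. Put $f_j=f(\Phi_j)$ and $E_j=|\nabla\Phi_j|^2+\kappa_j|\mu(\Phi_j)|^2$. Then $\Delta f_j=E_j+\langle\mathcal R\Phi_j,\Phi_j\rangle$. The mean value inequality and integration against the Green function give
$$\sup_M|\Phi_j|\le C,\qquad\Delta f_j\ge E_j-C,\qquad\int_M\operatorname{dist}(x,\cdot)^{2-n}E_j\le C\quad\text{for all }x.\tag{4.1}$$

Work in finitely many local trivializations. Let $H:S\to\mathbb R^N$ be an invariant polynomial map that separates orbits. Since $|d(H(\Phi_j))|\le C(1+|\nabla\Phi_j|)$, a subsequence of $H(\Phi_j)$ converges weakly in $W^{1,2}$ and almost everywhere. So the orbits of $\Phi_j$ converge almost everywhere to a limit $\nu$. It takes values in $\mu^{-1}(0)/G$, because $\int|\mu(\Phi_j)|^2\le C/\kappa_j$.

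Fix any $x\in M$, and write $B_t=B_t(x)$. By (4.1) and lower semicontinuity, $\operatorname{dist}(x,\cdot)^{2-n}|d(H(\nu))|^2$ is integrable near $x$. Hence
$$t^{2-n}\int_{B_t}|d(H(\nu))|^2\to0\qquad\text{as }t\to0.$$
By the Poincaré inequality, there are radii $t_i\to0$ and a point $T\in\mu^{-1}(0)$ with $t_i^{-n}\int_{B_{t_i}}|H(\nu)-H(T)|^2\to0$.

Let $U$ be the barrier for $T$. On bounded sets, $U$ is a continuous function of $H$. Therefore
$$t_i^{-n}\int_{B_{t_i}}U(\nu)\to0.\tag{4.2}$$

The triple $(\Phi_j,\nabla\Phi_j,\kappa_j)$ is admissible. Since $U$ is invariant, the chain rule holds for the connection $d+A_j$. This connection differs from $\nabla$ by the fixed term $A^0$, which commutes with $A_j$. Thus (2.1) gives
$$\Delta\big(U(\Phi_j)\big)=\mathcal LU+O(1+|\nabla\Phi_j|)\ge-C(1+|\nabla\Phi_j|).$$
Together with (4.1), this shows that $\Delta(U(\Phi_j)+tf_j)\ge-C/t$ for $0<t\le1$. The mean value inequality on $B_t$ now gives
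$$\sup_{B_{t/2}}U(\Phi_j)\le Ct^{-n}\int_{B_t}U(\Phi_j)+Ct,$$
with $C$ independent of $j$ and $t$.

Take $t=t_i$, let $j\to\infty$, and use (4.2). Since $U$ vanishes only on $G\cdot T$, for every $\varepsilon>0$ there is a ball about $x$ on which $\operatorname{dist}(\Phi_j,G\cdot T)<\varepsilon$ for all large $j$.

Finitely many such balls cover $M$. So the orbits of $\Phi_j$ form a uniformly Cauchy sequence, and $\nu$ is continuous. This proves Theorem 1(1), apart from Hölder continuity.

## 5. The structure of the limit

### 5.1 The spectral section

We use Almgren's space $\mathcal A_Q(V)$ of unordered $Q$-tuples, with the Sobolev theory of [DS]. Quadratic expressions in a $Q$-valued section are summed over its sheets. A *$Q$-valued solution* is a continuous $W^{1,2}_{\rm loc}$ section $s=\sum_l[\![s_l]\!]$ with $Ds_l=0$ almost everywhere.

Near a point $x$, a continuous section $s$ splits into clusters around the distinct points of $s(x)$. This gives the following criterion.

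> $(*)$ A continuous $W^{1,2}_{\rm loc}$ section is a solution if and only if, near every $x$, the mean $z$ of each cluster satisfies $Dz=0$.

Necessity is clear. For sufficiency, consider the points near $x$ at which $s$ has as many distinct values as at $x$. On this set every sheet equals the mean of its cluster, so their derivatives agree almost everywhere on it. Countably many such sets cover the domain.

Fix a faithful unitary representation of $G$ that contains $\mathfrak g\otimes\mathbb C$. Let $\beta_1,\dots,\beta_Q$ be its real weights, listed with multiplicity, and put
$$s=\sum_l[\![\beta_l(\nu)]\!].$$

**Lemma 5.1.** *The section $s$ is a $Q$-valued solution.*

*Proof.* Regard $\tilde\varphi_j=-i\varphi_j$ as a $V$-valued Hermitian matrix. For a vector $v$ in a local trivialization of $V$, the ordered eigenvalues of $\langle v,\tilde\varphi_j\rangle$ are Lipschitz invariant functions of $\varphi_j$. They are therefore bounded in $W^{1,2}$, and they converge uniformly to the ordered values of $\langle v,s\rangle$. Almgren's embedding consists of finitely many functions of this kind, so $s\in W^{1,2}$.

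Fix $x$, and choose $v$ to separate the distinct points of $s(x)$. Near $x$, let $P_j$ be the spectral projection of $\langle v,\tilde\varphi_j\rangle$ belonging to one cluster. Then $z_j=\operatorname{tr}(P_j\tilde\varphi_j)$ converges uniformly to the sum of that cluster.

We have $|\nabla P_j|\le C(1+|\nabla\varphi_j|)$, and $\nabla P_j$ is off-diagonal with respect to $P_j$. Moreover $[P_j,\tilde\varphi_j]\to0$ uniformly, because $\varphi_j$ approaches the commuting tuples uniformly. Since $D_{A_j}\varphi_j=0$,
$$|Dz_j|\le C\,|\nabla P_j|\,|[P_j,\tilde\varphi_j]|\to0\quad\text{in }L^2.$$
Now apply $(*)$. ∎

### 5.2 Regularity of $Q$-valued solutions

Let $Z(s)$ be the closed set of points near which the number of distinct values of $s$ is not constant.

**Proposition 5.2.** *Every $Q$-valued solution is locally Hölder continuous, and $\dim_{\mathcal H}Z(s)\le n-2$.*

We use three known facts about $Q$-valued maps on Euclidean domains.

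* **(Q1)** (The paired Stokes formula of [L].) If $\sum[\![(u_l,v_l)]\!]$ is in $W^{1,2}$ and $\sum[\![u_l]\!]$ has compact support, then $\int\sum_l(\partial_iu_l\,\partial_mv_l-\partial_mu_l\,\partial_iv_l)=0$.
* **(Q2)** ([DS, Theorem 0.8 and Proposition 3.10].) There is a constant $\Lambda_0$ with $(n-2)\Lambda_0<1$ such that every $g\in W^{1,2}(\partial B_t,\mathcal A_Q)$ has an extension $w$ with $\int_{B_t}|\partial w|^2\le\Lambda_0t\int_{\partial B_t}|\partial g|^2$.
* **(Q3)** (Almgren; see [DS, Theorem 0.11].) Off a closed set of dimension at most $n-2$, a Dirichlet minimizer is locally a sum of harmonic sheets, any two of which are identical or disjoint.

Step 1 below follows Stanbury [S], who uses a null Lagrangian to show that the derivative of a $Q$-valued harmonic function is minimizing. Steps 2–4 adapt Almgren's arguments.

*Proof.* **Step 1: minimality.** For any $Q$-valued $W^{1,2}$ section $u$, set $J(u)_i=\sum_m\langle u,\sigma_{im}\nabla_mu\rangle$. Then, in the sense of distributions,
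$$|Du|^2=|\nabla u|^2+\langle\mathcal Ru,u\rangle+\operatorname{div}J(u).$$
For smooth sections this is the Weitzenböck formula. In local coordinates, its weak form uses only the chain rule and the cancellation of antisymmetrized second derivatives. For $Q$-valued sections, (Q1) supplies that cancellation.

It follows that a solution $s$ minimizes $\int(|\nabla s|^2+\langle\mathcal Rs,s\rangle)$ under compactly supported changes. Also, $Ds=0$ gives $J(s)=-\frac12\nabla|s|^2$, so
$$\tfrac12\Delta|s|^2=|\nabla s|^2+\langle\mathcal Rs,s\rangle.\tag{5.1}$$

**Step 2: the Hölder estimate.** Use normal coordinates and a radial frame on a small ball, on which $|s|\le L$. Put $I_0(t)=\int_{B_t}|\partial s|^2$. Compare $s$ with the extension from (Q2), retracted onto $\{|w|\le L\}$. For almost every $t$ this gives
$$I_0(t)\le(1+Ct)\Lambda_0\,tI_0'(t)+CL^2t^n.$$
Choose $\alpha\in(0,1)$ with $(n-2+2\alpha)\Lambda_0<1$. For small $t$ we get $(t^{2-n-2\alpha}I_0)'\ge-CL^2t^{1-2\alpha}$.

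Equation (5.1) supplies the usual supremum and Caccioppoli bounds. Morrey's lemma [DS, Proposition 2.14] then gives, for small $t$,
$$\sup_{B_t}|s|^2+t^{2\alpha}[s]_{\alpha,B_t}^2+t^{2-n}\int_{B_t}|\nabla s|^2\le Ct^{-n}\int_{B_{4t}}|s|^2.\tag{5.2}$$

**Step 3: doubling.** About a fixed centre, put
$$h(t)=\int_{\partial B_t}|s|^2,\qquad I(t)=\int_{B_t}\big(|\nabla s|^2+\langle\mathcal Rs,s\rangle\big).$$
By (5.1), for almost every $t$,
$$I=\int_{\partial B_t}\langle s,\nabla_rs\rangle,\qquad h'=\frac{n-1}th+2I+O(h).$$
By minimality, $s$ is stationary under radial deformations of the domain, lifted by parallel transport. This gives
$$I'=\frac{n-2}tI+2\int_{\partial B_t}|\nabla_rs|^2+O\Big(\int_{B_t}|\nabla s|^2+\frac1t\int_{B_t}|s|^2+h\Big).$$

We have $\int_{B_t}|s|^2\le C(th+t^2\int_{B_t}|\nabla s|^2)$. So, for small $t$,
$$I+\frac ht\ge\frac12\Big(\int_{B_t}|\nabla s|^2+\frac ht\Big),$$
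and the error in the formula for $I'$ is $O(I+h/t)$. Where $h>0$, the Cauchy–Schwarz inequality shows that $\mathcal N=1+tI/h\ge\frac12$ satisfies $\mathcal N'\ge-C\mathcal N$. Also
$$\big(\log(t^{1-n}h)\big)'=\frac{2(\mathcal N-1)}t+O(1).$$

Hence, if $h(t_1)>0$ for one small $t_1$, then $h>0$ on $(0,t_1]$ and $h(2t)\le Ch(t)$ for $t\le t_1/2$. The allowed size of $t_1$ is locally uniform in the centre. Consequently, a nonzero solution on a connected domain vanishes on no open set and has the doubling property at every point.

**Step 4: the zero set.** Let $s$ be a nonzero solution with mean zero on a connected domain. We claim that $Z_0=\{|s|=0\}$ has dimension at most $n-2$.

Suppose that $\mathcal H^\tau(Z_0)>0$ for some $\tau>n-2$. Then there are $x\in Z_0$ and $t_i\to0$ with $\mathcal H^\tau_\infty(Z_0\cap\overline B_{t_i}(x))\ge ct_i^\tau$. Rescale $B_{t_i}(x)$ to the unit ball, and normalize $s$ in $L^2$ there.

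By doubling and (5.2), a subsequence converges locally uniformly, with locally bounded energy, to a nonzero map $s_\infty$ on $\mathbb R^n$ with mean zero. By $(*)$, it solves the constant-coefficient equation. By Step 1, it is Dirichlet minimizing.

Upper semicontinuity of $\mathcal H^\tau_\infty$ shows that the zero set of $s_\infty$ has positive $\mathcal H^\tau$-measure. So $s_\infty$ has a zero outside the exceptional set in (Q3). Near that zero all sheets coincide, and hence vanish. This contradicts Step 3.

**Step 5: induction on $Q$.** The case $Q=1$ is trivial. The mean of $s$ is a smooth solution, and subtracting it does not change $Z(s)$. If the result is zero on a connected domain, then $Z(s)$ is empty there. Otherwise its zero set has dimension at most $n-2$ by Step 4. Near any other point, $s$ splits into disjoint solutions with fewer sheets, to which the induction hypothesis applies. ∎

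### 5.3 End of the proof of Theorem 1

Set $Z=Z(s)$ for the spectral section $s$. The map $\lambda\mapsto(\beta_l(\lambda))_l$ is a linear embedding of $V\otimes\mathfrak t$ into $V^Q$.

Along a short geodesic of length $t$, lift $\nu$ continuously to $V\otimes\mathfrak t$. In $V^Q$, the lift stays within $Ct^\alpha$ of the finitely many permutations of its initial value. By connectedness it moves at most $2Q!\,Ct^\alpha$. Hence $\nu$ is Hölder continuous.

Let $x\notin Z$, and fix a representative $\lambda(x)$ of $\nu(x)$. For $y$ near $x$, choose a representative $\lambda(y)$ close to $\lambda(x)$. Each cluster of $s(y)$ is a single point, so each $\beta_l(\lambda(y))$ is a cluster mean. Thus $\lambda$ is smooth and $D\lambda=0$.

The roots and $0$ occur among the $\beta_l$. So, near $x$, each root vanishes on $\lambda$ either identically or nowhere, and the centralizer is locally constant. Finally, $M\setminus Z$ is connected because $\dim_{\mathcal H}Z\le n-2$. ∎

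## 6. Decoupling and convergence of connections

Fix $x_0\in M$, a local trivialization, and a representative $T$ of $\nu(x_0)$ with centralizer $\mathfrak h$. By Theorem 1, $\Phi_j$ is as close to $G\cdot T$ as we wish on a small ball $B_{2t}=B_{2t}(x_0)$, for all large $j$. We drop the index $j$.

### 6.1 A differential inequality

Let $Y$ be the set of conjugates of elements of $V\otimes\mathfrak h$ near $T$. In the tubular neighbourhood of $G\cdot T$, it is the subbundle with fibre $V\otimes\mathfrak h\subset N_T$. Hence $Y$ is a submanifold of $V\otimes\mathfrak g$. Set
$$v=\tfrac12\operatorname{dist}(\varphi,Y)^2.$$

At a given point we may conjugate so that $\varphi=y+\chi$, where $y\in V\otimes\mathfrak h$ is the nearest point of $Y$ and $\chi\in V\otimes\mathfrak m$ is normal to $Y$. Conjugating $\mathfrak h$ back defines a subbundle of $\operatorname{ad}P$. Its projection $\Pi$ is a smooth equivariant function of $\varphi$, and $\varphi-\Pi\varphi=\chi$.

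Both $v$ and $\Pi$ are unchanged by small rotations of $V$. So the chain rule for them holds with the full covariant derivative $p=\nabla\varphi$, with no error term. Since $\Pi$ is constant on $V\otimes\mathfrak h$ near $T$,
$$|\nabla\Pi|\le C(|p_{\mathfrak m}|+|\chi||p|).\tag{6.1}$$

The Hessian of $\frac12\operatorname{dist}(\cdot,Y)^2$ at $y+\chi$, evaluated on $p_i$, is
$$|p_i^\perp|^2-\langle\chi,\mathrm{II}_y(p_i^\top,p_i^\top)\rangle+O(|\chi|^2|p_i|^2).$$
The second fundamental form $\mathrm{II}_y$ vanishes on pairs of vectors in $V\otimes\mathfrak h$, because $Y$ contains an open piece of that linear space. So the middle term is $O(|\chi||p_{\mathfrak m}||p|)$.

The $\gamma_i$ act only on the factor $V$, so $\sum\gamma_i(p_i)_{\mathfrak m}=0$. Applying (3.3) to $p_{\mathfrak m}$ gives $|p^\perp|\ge c|p_{\mathfrak m}|$ at $y=T$, and hence for $y$ near $T$ by continuity. Also $\langle\chi,\mathcal R\varphi\rangle=\langle\chi,\mathcal R\chi\rangle$. Therefore
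$$\Delta v\ge c|p_{\mathfrak m}|^2-C(1+|\nabla\Phi|^2)v+\kappa\langle\mu(\Phi),\mu(\varphi,\chi)\rangle.\tag{6.2}$$

Lemma 2.1 and continuity give $|\mu(y,\chi)|\ge c|\chi|$. By (2.3), $\mu(y)$ is orthogonal to $\mu(y,\chi)$. Since $\mu(y)$ and $\chi$ are small,
$$\langle\mu(\varphi),\mu(\varphi,\chi)\rangle=2|\mu(y,\chi)|^2+O\big((|\mu(y)|+|\chi|)|\chi|^2\big)\ge cv.\tag{6.3}$$

### 6.2 A maximum principle

Uniform convergence lets us absorb the term $|\nabla\Phi|^2v$ in (6.2). Given $C_2$, choose $0<\varepsilon\le1/(6C_2)$, and shrink the ball so that $|f(\Phi)-f(T)|\le\varepsilon$ on it. The function
$$g=-\tfrac12\log\big(f(T)+2\varepsilon-f(\Phi)\big)$$
is bounded independently of $j$. By (4.1),
$$\Delta g\ge2|\nabla g|^2+C_2|\nabla\Phi|^2-C.$$

Let $u\ge0$ and $\eta$ be smooth. Suppose that $\log u+g+\eta$ has a local maximum at a point where $u>0$ and
$$\Delta u\ge\big(\Theta-C_2(1+|\nabla\Phi|^2)\big)u.$$
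At this point $|\nabla\log u|^2\le2|\nabla g|^2+2|\nabla\eta|^2$. The inequality $\Delta(\log u+g+\eta)\le0$ then gives
$$\Theta\le C+2|\nabla\eta|^2-\Delta\eta.\tag{6.4}$$

### 6.3 Proof of Theorem 2

Here $\Phi=\varphi$. By (6.2) and (6.3), we may take $u=v$ and $\Theta=c\kappa$. Choose $\eta=-\epsilon_0\sqrt\kappa\,\operatorname{dist}(x_0,\cdot)^2$ with $\epsilon_0$ small.

For large $\kappa$, (6.4) is impossible. So, unless $v\equiv0$, the maximum of $\log v+g+\eta$ on $\overline B_{2t}$ lies on the boundary. Hence $v\le Ce^{-c\sqrt\kappa}$ on $B_t$.

Integrating (6.2) against a cutoff and using (4.1) gives $\int_{B_{t/2}}|p_{\mathfrak m}|^2\le Ce^{-c\sqrt\kappa}$. The theorem follows from (6.1) and the identity $a-\Pi a=R\chi$. ∎

### 6.4 Proof of Theorem 3

Regularity is an open condition, so it holds at some point of $M\setminus Z$. By Theorem 1(2), it holds on all of $M\setminus Z$. For $x_0$ in this set, $\mathfrak h$ is abelian. Thus $\mu(y)=0$, and
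$$c|\chi|\le|\mu(\varphi)|\le C|\chi|,\qquad2\mu(\varphi,\chi)=\mu(\varphi)+\mu(\chi).\tag{6.5}$$

**Parts (1) and (2).** The curvature bounds follow from Theorem 2, (6.5) and the curvature equations.

For (Flat), we have $|F_A|\le CR^2$ and $|a|\le CR$ on $M$. On balls of radius $c/R$, Uhlenbeck's Coulomb gauge [U] and elliptic regularity give $|\nabla^mF_A|\le C_mR^{m+2}$. Interpolating with the exponential bound shows that every $\nabla^mF_A$ tends to zero locally uniformly on $M\setminus Z$.

Uhlenbeck compactness now gives smooth convergence to a flat connection on $\Omega$. The fields $\varphi_j$ are bounded and solve $D_{A_j}\varphi_j=0$, so a subsequence of them also converges smoothly. The limit is commuting by Theorem 1.

**Part (3).** Write $\hat\Psi=\Psi/R$ and $u=2v+\frac12|\hat\Psi|^2$. By Lemma 2.2 and (6.5), $|\chi|+|\hat\Psi|^2\le C|\mu(\Phi)|$. Add the equation for $\frac12|\hat\Psi|^2$ to twice (6.2). The terms containing $\kappa$ sum to
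$$\kappa\langle\mu(\Phi),\mu(\Phi)+\mu(\chi)\rangle\ge\tfrac12\kappa|\mu(\Phi)|^2\ge c\kappa u^2.$$
So (6.4) applies with $\Theta=c\kappa u$.

Take $\eta=2\log w$, where $w=4t^2-\operatorname{dist}(x_0,\cdot)^2$. At the maximum of $ue^gw^2$ we obtain $\kappa uw^2\le C$. Hence $|\hat\Psi|^2\le C/\kappa$ on $B_t$; that is, the unrescaled spinor $\Psi$ is bounded there.

On $B_t$, the last term in (6.2) is now at least $c\kappa v-C\sqrt v$. This is at least $\frac12c\kappa v$ wherever $v\ge C_3\kappa^{-2}$, for a suitable $C_3$. Repeat the argument of §6.3, with $\eta$ centred at an arbitrary point of $B_{t/2}$. The maximum occurs either on the boundary or at a point where $v\le C_3\kappa^{-2}$. Therefore $|\chi|\le C/\kappa$ on $B_{t/2}$, and $|F_A|\le C\kappa|\mu(\Phi)|\le C$ there.

Uhlenbeck compactness and elliptic estimates for the two Dirac equations give the stated weak convergence. The Dirac equations pass to the limit.

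Integrating (6.2) once more and using (6.1) gives $\nabla_{A_j}\Pi_j\to0$ locally in $L^2$. So the limiting Cartan subbundle is parallel, and $F_A$ takes values in it. Finally, (2.3) shows that
$$\Pi_jF_{A_j}=\Pi_j\mu(\Psi_j)+O(\kappa_j|\chi_j|^2).$$
The error tends to zero, so $F_A=\Pi\mu(\Psi)$. ∎
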